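\documentclass[journal,onecolumn,romanappendices]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\snr}{\mathsf{snr}}
\newcommand{\pots}{U_{\mathrm{s}}}
\newcommand{\potc}{U_{\mathrm{c}}}
\newcommand{\shft}{\mathsf{S}}
\newcommand{\uu}{\underline{u}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Threshold Saturation for Spatially-Coupled Weighing Designs and the Query Complexity of Coin Weighing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The coin-weighing problem, also called quantitative group testing, asks how many weighings on a spring scale are needed to find $k$ counterfeit coins among $n$.
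Non-adaptive strategies need about $m^*=2\log\binom nk/\log k$ weighings.
Two gaps have remained around this number.
The non-adaptive strategies known to attain it use exhaustive search, except when about half the coins are counterfeit, and the known lower bound for adaptive strategies is only $m^*/2$.

In this paper, both gaps are closed for every $k\le n/2$ that tends to infinity.
A randomized non-adaptive design with $(1+\epsilon)m^*$ weighings is decoded exactly, with high probability, in $O(n^2)$ operations.
Every adaptive strategy with $(1-\epsilon)m^*$ weighings fails with high probability.
For sparse sets, the design is spatially coupled, and a potential function shows that its threshold saturates to $m^*$.
Sharp thresholds are also obtained for weighings with Gaussian noise.
\end{abstract}

\section{Introduction}

The coin-weighing problem goes back to S\"oderberg and Shapiro \cite{SS} and to Erd\H{o}s and R\'enyi \cite{ER}.
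Some of $n$ coins are counterfeit, and weighing a set of coins reveals how many counterfeit coins it contains.
A strategy is \emph{non-adaptive} if all sets are chosen in advance, and \emph{adaptive} otherwise.
When the number of counterfeit coins is unrestricted, a non-adaptive strategy needs $(2-o(1))n/\log_2 n$ weighings \cite{ER}.
The constructions of Lindstr\"om \cite{Lin} and of Cantor and Mills \cite{CM} match this bound.

With $k$ counterfeit coins, the corresponding non-adaptive bound is
\begin{align}
  \label{eq:mstar0}
  m^*=\frac{2\log\binom nk}{\log k},
\end{align}
see \cite{Dja,SC}.
Random designs attain it under exhaustive search, both for $k=n^\theta$ with $0<\theta<1$ \cite{GHKL,FL} and for $k$ proportional to $n$ \cite{EA}.
The known efficient decoders for these designs need more weighings by a factor of order $\log k$.

The closest earlier work is by Hahn-Klimroth and M\"uller \cite{HM}.
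For $k=n^\theta$, they used a spatially-coupled design to reduce this loss to a constant factor that depends on $\theta$; see also the concatenated designs of \cite{SJ}.
For $k$ proportional to $n$, spatial coupling with approximate message passing gives almost exact recovery from $o(n)$ weighings \cite{TPV}, while \cite{Lin,CM} attain \eqref{eq:mstar0} only if $k/n\to1/2$.
To our knowledge, it has remained open whether a non-adaptive strategy can attain \eqref{eq:mstar0} in polynomial time.

A second question is whether adaptivity helps.
Bshouty \cite{Bsh} gave an efficient adaptive strategy with $(1+o(1))m^*$ weighings for $k\to\infty$ and $k=o(n)$.
The best adaptive lower bound that we know of counts the $k+1$ possible outcomes of a weighing, and gives only $m^*/2$.
The same factor of two appears in the unrestricted problem, and hence in the black-box complexity of \textsc{OneMax} \cite{Doe}.

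In this paper, both questions are answered.
The results for a noiseless scale are as follows, where $k\to\infty$, $k\le n/2$, and $\epsilon>0$ is fixed.
The precise statements, which allow noise, are Theorems \ref{thm:sparse}, \ref{thm:converse}, and \ref{thm:dense}.

\begin{theorem*}
There is a random non-adaptive design with at most $(1+\epsilon)m^*$ weighings, and a decoder using $O(n^2)$ arithmetic operations, that finds any fixed set of $k$ counterfeit coins with probability tending to one.
\end{theorem*}

\begin{theorem*}
Every adaptive strategy with at most $(1-\epsilon)m^*$ weighings finds a uniformly random set of $k$ counterfeit coins with probability tending to zero.
\end{theorem*}

Thus, neither adaptivity nor unlimited computation lowers the leading term.
In particular, the unrestricted problem has adaptive complexity $(2+o(1))n/\log_2 n$.
When the noise variance is proportional to $k$, we also determine the non-adaptive threshold for almost exact recovery and attain it efficiently (Theorem \ref{thm:heavy}).

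Our main tool is threshold saturation \cite{KRU}, in the potential-function form of Yedla et al.\ \cite{YJNP} and of Kumar, Young, Macris, and Pfister \cite{KYMP}.
Their key observation is that shifting a profile along a coupled chain changes the coupled potential by the energy gap of the single system.
A positive gap therefore prevents the decoding front from stopping.
We apply this argument with a coupling width that grows almost as fast as $k$.

Several other ingredients have precedents.
Block-by-block decoding with weighted scores is used in \cite{CGHL,HM}, and the same logarithmic gain from coupling occurs for sparse superposition codes \cite{RHV}.
Our decoder asks the scores to be only approximately right, and removes their errors before the front advances.
This separation, together with the large coupling width, yields the sharp constant.
For very dense sets, we replace the chain by a triangular design of the type used in \cite{Lin,Bsh}.
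The converse uses an entropy-decrement argument, in the spirit of correlation rounding \cite{RT} and of dependence-balance bounds for channels with feedback \cite{HW}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{The Weighing Model}

The counterfeit coins are described by a vector $x\in\{0,1\}^n$ of known weight $k$.
Weighing a set $B$ returns $k_B+\sigma z$, where $k_B=\sum_{c\in B}x_c$ and $z$ is a fresh standard Gaussian variable.
The classical problem has $\sigma=0$.

All limits are taken as $n\to\infty$, with $k=k(n)\to\infty$ and $k\le n/2$.
Logarithms are natural unless a base is shown, and we write
\begin{align*}
  \ell\triangleq\log\frac nk,\qquad \kappa\triangleq\log k .
\end{align*}
Except in Section \ref{sec:heavy}, we assume that $\sigma^2\le k^\alpha$ for a fixed $\alpha\in(0,1)$, and we extend \eqref{eq:mstar0} by
\begin{align*}
  \Lambda\triangleq\log\frac{k}{1+\sigma^2},\qquad m^*\triangleq\frac{2\log\binom nk}{\Lambda}.
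\end{align*}
Then $\Lambda=\Theta(\kappa)$ and $m^*=o(n)$.
Since $\binom nk\ge(n/k)^k$,
\begin{align}
  \label{eq:mlower}
  m^*\ge\frac{2k\ell}{\Lambda}\ge\frac{2k\ell}{\kappa}\ge\frac k\kappa .
\end{align}
Implied constants may depend on $\alpha$ and on the other fixed parameters.

\subsection{Tail Bounds}

A set of size $N$ has at most $(eN/d)^d$ subsets of size at most $d$, for $1\le d\le N$.
If $X$ is binomial or hypergeometric with mean at most $\mu$, then the Chernoff bound \cite{Hoe} gives
\begin{align}
  \label{eq:chernoff}
  \Pr\big(X>(1+\gamma)\mu\big)\le e^{-\gamma^2\mu/3},\qquad 0<\gamma\le1 .
\end{align}

A random variable $Z$ is \emph{$V$-subgaussian} if $\E e^{\lambda Z}\le e^{\lambda^2V/2}$ for all real $\lambda$.
In that case, $\Pr(|Z|\ge t)\le2e^{-t^2/(2V)}$.
A \emph{sign} is a uniform element of $\{-1,1\}$.
The sum of at most $d$ independent signs and an independent centered Gaussian of variance $v$ is $(d+v)$-subgaussian.

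\begin{proposition}
\label{prop:mgf}
Let $S$ be a sum of $D$ independent signs, and let $Z$ be $V$-subgaussian and independent of $S$.
If $D/V\le\beta\le1/2$ and $0\le\lambda\le1$, then
\begin{enumerate}[i)]
\item $\E\exp(\lambda SZ/V)\le\exp\big((\lambda^2/2+\beta)D/V\big)$,
\item $\E\exp(-\lambda S(S+Z)/V)\le\exp\big((\lambda^2/2-\lambda+\beta)D/V\big)$.
\end{enumerate}
\end{proposition}
\begin{IEEEproof}
See Appendix \ref{app:mgf}.
\end{IEEEproof}

\subsection{Signed Weighings and Correctors}

A \emph{signed weighing} of a set $B$ draws independent signs $\xi_c$ for $c\in B$, puts $\xi_c=0$ elsewhere, and weighs the coins with $\xi_c=1$.
If the result is $y$ and the decoder knows $k_B$, it can form
\begin{align}
  \label{eq:signed}
  2y-k_B=\ip{\xi}{x}+2\sigma z .
\end{align}
We call \eqref{eq:signed} the \emph{signed outcome}.

\begin{definition}
Let $d\ge1+\sigma^2$ and $N=\lceil120\,d\log n\rceil$.
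A \emph{$d$-corrector} for $B$ consists of $N$ weighings of $B$ itself and $N$ independent signed weighings of $B$.
\end{definition}

\begin{proposition}
\label{prop:corrector}
A $d$-corrector for $B$ has the following properties.
\begin{enumerate}[i)]
\item It determines $k_B$, with error probability at most $2n^{-3}$.
\item Let $\tilde x\in\{0,1\}^B$ be a fixed vector that differs from $x$ on at most $d$ coins.
Given $\tilde x$ and $k_B$, the corrector determines $x$ on $B$ in $O(N|B|)$ operations, with error probability at most $2|B|n^{-3}$.
\end{enumerate}
\end{proposition}
\begin{IEEEproof}
See Appendix \ref{app:corrector}.
\end{IEEEproof}

The weighings of a corrector do not depend on $\tilde x$, so they can be made in advance.

\section{Random Weighing Ensembles}
\label{sec:ensembles}

\subsection{Single System}

\begin{definition}
For a rate $R>0$ and a signal-to-noise ratio $\snr>0$, the \emph{potential} of the single system is
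\begin{align*}
  \pots(u)\triangleq\frac R2\log(1+\snr\,u)-\ell u,\qquad 0\le u\le1 .
\end{align*}
The \emph{energy gap} is $\Delta E\triangleq\pots(1)-\pots(0)=\frac R2\log(1+\snr)-\ell$.
\end{definition}

\begin{remark}
The following informal picture motivates the definition and is not used in any proof.
Make $Rk$ signed weighings of all the coins, with noise of variance $k/\snr$ in each signed outcome.
Suppose that all but a fraction $u$ of the counterfeit coins have been found and subtracted.
The correlation of the outcomes with the signs of one coin then has signal-to-noise ratio $R\,\snr/(1+\snr\,u)$.
To single out the counterfeit coins among $e^\ell$ times as many genuine ones, this ratio must exceed $2\ell$.
That is the condition $\pots'(u)>0$.
An uncoupled correlation decoder starts at $u=1$, so it needs $R>2\ell$ however small the noise is.
In contrast, the energy gap is positive as soon as $R$ exceeds the \emph{potential threshold} $2\ell/\log(1+\snr)$.
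\end{remark}

\subsection{Coupled System}

Fix $\gamma\in(0,1/8]$.
The $(L,w,r)$ \emph{spatially-coupled ensemble} is constructed as follows.
Each coin is placed, independently and uniformly, in one of the blocks $B_1,\dots,B_L$.
Blocks with other indices are empty.
Let $L_w\triangleq L+w-1$.
At each position $t\in\{1,\dots,L_w\}$, we make $r$ independent signed weighings of the \emph{window} $B_{t-w+1}\cup\dots\cup B_t$.
The sign vector of weighing $a$ is denoted by $\xi_a$.

Put $s\triangleq(1+\gamma)k/L$.
The partition is \emph{balanced} if each block has at most $s$ counterfeit coins and at most $se^\ell$ coins in total.
By \eqref{eq:chernoff},
\begin{align}
  \label{eq:balanced}
  \Pr(\text{the partition is not balanced})\le2Le^{-\gamma^2k/(3L)} .
\end{align}

The decoder has a parameter $\tau>0$ and treats the blocks from left to right.
At step $j$, it holds an estimate $\hat x\in\{0,1\}^n$ supported on $B_1\cup\dots\cup B_{j-1}$.
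It uses the $rw$ weighings at positions $j,\dots,j+w-1$, which are those whose windows include $B_j$.
For a weighing $a$ at position $j+i-1$, let $\tilde y_a$ be the signed outcome minus $\ip{\xi_a}{\hat x}$, and let $V_a\triangleq\tau^2+is$.

\begin{definition}
The \emph{score} of a coin $c\in B_j$ and the \emph{gain} of the decoder are
\begin{align*}
  T_c\triangleq\sum_a\frac{\xi_{a,c}\,\tilde y_a}{V_a},\qquad
  \Gamma\triangleq\sum_a\frac1{V_a}=\sum_{i=1}^w\frac{r}{\tau^2+is}.
\end{align*}
The \emph{tentative estimate} on $B_j$ declares $c$ counterfeit if $T_c\ge(1-\gamma)\Gamma$.
\end{definition}

We associate with this ensemble the single system that has
\begin{align*}
  R=\frac rs,\qquad \snr=\frac{ws}{\tau^2}.
\end{align*}

\begin{definition}
For $\uu\in[0,1]^{L_w}$, with $u_t=0$ for $t\le0$, the \emph{coupled potential} is
\begin{align}
  \label{eq:potc}
  \potc(\uu)\triangleq\sum_{t=1}^{L_w}\left[\frac R2\log\Big(1+\frac{\snr}{w}\sum_{i=0}^{w-1}u_{t-i}\Big)-\ell u_t\right].
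\end{align}
The \emph{front} at $j\in\{1,\dots,L\}$ is the profile with $u_t=0$ for $t<j$ and $u_t=1$ for $j\le t\le L_w$.
\end{definition}

The front describes the decoder just before step $j$.
Like the modified system of \cite{KYMP}, it ignores the help available at the right boundary.

\section{Threshold Saturation for Coin Weighing}
\label{sec:saturation}

\subsection{Achievability for Sparse Sets}

The proof has three steps.
Lemmas \ref{lem:shift} and \ref{lem:gain} use the shift argument to bound the gain in terms of the energy gap.
Lemma \ref{lem:step} shows that a gain slightly above $2\ell$ leaves few errors in a block.
Theorem \ref{thm:sparse} then removes these errors with correctors of negligible total size.

\begin{definition}
The \emph{shift} of a profile $\uu$ is given by $[\shft\uu]_t\triangleq u_{t-1}$ for $1\le t\le L_w$.
\end{definition}

\begin{lemma}
\label{lem:shift}
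If $\uu$ is a front, then $\potc(\uu)-\potc(\shft\uu)=\Delta E$.
\end{lemma}
\begin{IEEEproof}
In \eqref{eq:potc}, the first term for $\shft\uu$ vanishes.
For $t\ge2$, term $t$ for $\shft\uu$ equals term $t-1$ for $\uu$.
The difference is therefore the last term for $\uu$.
This term equals $\pots(1)=\Delta E$, because $u_L=\dots=u_{L_w}=1$.
\end{IEEEproof}

\begin{lemma}
\label{lem:gain}
The gain satisfies $\Gamma/2-\ell\ge\Delta E-R\,\snr/(2w)$.
Equivalently,
\begin{align*}
  \Gamma\ge R\Big(\log(1+\snr)-\frac{\snr}{w}\Big).
\end{align*}
\end{lemma}
\begin{IEEEproof}
Let $\uu$ be a front, let $\eta=\snr/w=s/\tau^2$, and define $\phi(\theta)=\potc(\shft\uu+\theta(\uu-\shft\uu))$ on $[0,1]$.
Only one coordinate varies along this path, and
\begin{align*}
  \phi'(\theta)=\frac R2\sum_{i=1}^w\frac{\eta}{1+(i-1+\theta)\eta}-\ell .
\end{align*}
Hence $\phi'(1)=\Gamma/2-\ell$.
The function $\phi'$ is decreasing, and the sum for $\phi'(0)-\phi'(1)$ telescopes to at most $R\eta/2$.
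By Lemma \ref{lem:shift},
\begin{align*}
  \Delta E=\phi(1)-\phi(0)\le\phi'(0)\le\frac\Gamma2-\ell+\frac{R\eta}{2}.
\end{align*}
\end{IEEEproof}

\begin{lemma}
\label{lem:step}
Fix a balanced partition, a step $j$, and an estimate $\hat x$ with $d_0$ errors on $B_1\cup\dots\cup B_{j-1}$.
Suppose that the signed outcomes have independent centered Gaussian noises of variance $v$, independent of the signs, and that
\begin{align*}
  d_0+v\le\tau^2,\qquad \Gamma\ge2(1+4\gamma)\ell .
\end{align*}
Let $D$ be a positive integer such that $\beta\triangleq D/s$ satisfies
\begin{align*}
  \beta\le\frac{\gamma^2}{4},\qquad \log\frac e\beta\le\frac{\gamma^2\ell}{4}.
\end{align*}
Then the tentative estimate on $B_j$ has at most $2D$ errors, except with probability at most $2e^{-\gamma^2D\ell/4}$.
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:step}.
\end{IEEEproof}

\begin{theorem}
\label{thm:sparse}
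Fix $\epsilon>0$ and suppose that $\ell\ge(\log n)^{1/3}$.
For large $n$, there is a random non-adaptive design with at most $(1+\epsilon)m^*$ weighings, and a decoder using $O(n^2)$ operations, that recovers $x$ with probability $1-o(1)$, uniformly over $x$ of weight $k$.
\end{theorem}
\begin{IEEEproof}
Choose $\gamma\le\min\{1/8,\epsilon/7\}$, and take the coupled ensemble with
\begin{align*}
  L=\Big\lfloor\frac{k}{(1+\sigma^2)\kappa^5}\Big\rfloor,\qquad
  w=\Big\lfloor\frac L\kappa\Big\rfloor,\qquad
  r=\Big\lceil\frac{2(1+5\gamma)\ell s}{\Lambda}\Big\rceil .
\end{align*}
Set $\tau^2=s$ and $D=\lceil s/\kappa^3\rceil$.
Since $s\ge(1+\sigma^2)\kappa^5$, we have $D\ge(1+\sigma^2)\kappa^2$ and $r\to\infty$.
Add an independent $2D$-corrector for each block.

We first count the weighings.
Since $L_w=(1+o(1))L$, the chain contributes
\begin{align*}
  rL_w=(1+o(1))(1+5\gamma)(1+\gamma)\frac{2k\ell}{\Lambda}.
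\end{align*}
The correctors contribute $O(LD\log n)=O(k\kappa^{-3}\log n)$.
This is $O(k\ell/\kappa^2)$, because $\log n=\ell+\kappa\le2\ell\kappa$.
By \eqref{eq:mlower} and $(1+5\gamma)(1+\gamma)<1+7\gamma$, the total is at most $(1+\epsilon)m^*$ for large $n$.

The decoder first obtains the counts $k_{B_j}$ from the correctors and forms all signed outcomes.
At step $j$, it computes the tentative estimate on $B_j$, applies the corrector of $B_j$, and appends the result to $\hat x$.
If the residuals $\tilde y_a$ are updated after each step, every entry of the design is used a bounded number of times.
The cost is therefore $O(n^2)$.

Next, we check the hypotheses of Lemma \ref{lem:step} with $d_0=0$ and $v=4\sigma^2\le\tau^2$.
Here $\snr=w$ and $\log w=\Lambda-O(\log\kappa)=(1-o(1))\Lambda$.
For large $n$, Lemma \ref{lem:gain} gives
\begin{align*}
  \Gamma\ge\frac{2(1+5\gamma)\ell}{\Lambda}\,(\log w-1)\ge2(1+4\gamma)\ell .
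\end{align*}
Also, $\beta=(1+o(1))\kappa^{-3}\to0$ and $\log(e/\beta)=O(\log\log n)=o(\ell)$.

For each $j$, let $\tilde x^{(j)}$ be the tentative estimate computed from the true counts and the true values of $x$ on the earlier blocks.
Given the partition, these vectors are independent of the correctors.
Consider the event that the partition is balanced, all counts are found, each $\tilde x^{(j)}$ has at most $2D$ errors, and each corrector maps $\tilde x^{(j)}$ to the true block.
By \eqref{eq:balanced}, Lemma \ref{lem:step}, and Proposition \ref{prop:corrector}, this event fails with probability at most
\begin{align*}
  2ke^{-\gamma^2\kappa^5/3}+2ke^{-\gamma^2\kappa^2\ell/4}+4n^{-2}=o(1).
\end{align*}
On this event, induction on $j$ shows that the actual decoder computes $\tilde x^{(j)}$ at step $j$ and then recovers $x$ on $B_j$.
\end{IEEEproof}

\subsection{Converse for Adaptive Strategies}

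An adaptive strategy could beat $m^*$ only by making its outcomes unpredictable on a scale much larger than $\sqrt k$.
We show that this cannot happen often, because each such outcome uses up part of a bounded potential.

Let $x$ be uniform among the vectors of weight $k$, and fix a deterministic adaptive strategy with $m$ weighings.
Its $t$-th set $S_t$ is a function of the earlier outcomes $y^{t-1}=(y_1,\dots,y_{t-1})$.
Write $N_t=k_{S_t}$, so that $y_t=N_t+\sigma z_t$, and define
\begin{align*}
  \hat y_t\triangleq\E[N_t\mid y^{t-1}],\qquad Q\triangleq\sum_{t=1}^m(y_t-\hat y_t)^2 .
\end{align*}

\begin{lemma}
\label{lem:budget}
Every such strategy satisfies $\E Q\le2m\sigma^2+k^2\ell/2$.
\end{lemma}
\begin{IEEEproof}
Let $\pi_t(c)=\Pr(x_c=1\mid y^t)/k$.
This is a probability distribution on the coins, and it is a martingale in $t$.
Its Shannon entropy satisfies $H(\pi_0)=\log n$ and, since $\pi_t\le1/k$, also $H(\pi_t)\ge\log k$.
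The martingale property and Pinsker's inequality give
\begin{align*}
  \E\big[H(\pi_{t-1})-H(\pi_t)\big]
  =\E\sum_c\pi_t(c)\log\frac{\pi_t(c)}{\pi_{t-1}(c)}
  \ge2\,\E\big(\pi_t(S_t)-\pi_{t-1}(S_t)\big)^2 .
\end{align*}
Now $k\pi_{t-1}(S_t)=\hat y_t$ and $k\pi_t(S_t)=\E[N_t\mid y^t]$.
Summing over $t$, we obtain
\begin{align*}
  \sum_{t=1}^m\E\big(\E[N_t\mid y^t]-\hat y_t\big)^2\le\frac{k^2\ell}{2}.
\end{align*}
By the independence of $z_t$ and the orthogonality of conditional expectations,
\begin{align*}
  \E(y_t-\hat y_t)^2=\sigma^2+\E\big(N_t-\E[N_t\mid y^t]\big)^2+\E\big(\E[N_t\mid y^t]-\hat y_t\big)^2 .
\end{align*}
The middle term is at most $\E(N_t-y_t)^2=\sigma^2$, and the result follows.
\end{IEEEproof}

\begin{theorem}
\label{thm:converse}
Fix $\epsilon\in(0,1)$, and let $x$ be uniform among the vectors of weight $k$.
Every adaptive, possibly randomized, strategy with at most $(1-\epsilon)m^*$ weighings recovers $x$ with probability $o(1)$.
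No restriction on $\ell$ is needed.
\end{theorem}
\begin{IEEEproof}
By adding weighings, we may assume that there are exactly $m=\lfloor(1-\epsilon)m^*\rfloor$ of them.
If $\sigma<1$, give the strategy a noiseless scale, on which it can simulate the noise; this changes $\Lambda$ by at most $\log2$.
It thus suffices to treat $\sigma=0$ and $\sigma\ge1$.
By conditioning on its internal randomness, we may also assume that the strategy is deterministic.

By \eqref{eq:mlower}, $k^2\ell=O(mk\kappa)$.
Lemma \ref{lem:budget} then gives $\E Q=O(mk\kappa)$.
With $\rho=k\kappa^2$, Markov's inequality yields $\Pr(Q>m\rho)=O(1/\kappa)$.

Let $\mathcal Y$ be the set of possible transcripts with $Q\le m\rho$.
Its indicator is at most
\begin{align*}
  e^{m/2}\prod_{t=1}^m\exp\Big(-\frac{(y_t-\hat y_t)^2}{2\rho}\Big).
\end{align*}
Since $\hat y_t$ depends only on $y^{t-1}$, this product can be summed or integrated over $y_m,y_{m-1},\dots,y_1$ in turn.
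If $\sigma=0$, the outcomes are integers, and $|\mathcal Y|\le e^{m/2}(1+\sqrt{2\pi\rho})^m$.
If $\sigma\ge1$, then $\mathcal Y$ has volume at most $(2\pi e\rho)^{m/2}$, while the density of the transcript given $x$ is at most $(2\pi\sigma^2)^{-m/2}$.

Each transcript is decoded to a single vector.
Hence, in both cases,
\begin{align*}
  \Pr(\text{success and }Q\le m\rho)
  \le\binom nk^{-1}\exp\Big(\frac m2\big(\Lambda+O(\log\kappa)\big)\Big)
  \le\binom nk^{-\epsilon+o(1)},
\end{align*}
which tends to zero.
\end{IEEEproof}

\begin{remark}
Take $\sigma=0$.
For $k=o(n)$, Theorem \ref{thm:converse} shows that the deterministic strategy of \cite{Bsh} has the optimal leading constant.
For $k=\lfloor n/2\rfloor$, it shows that the designs of \cite{Lin,CM} are asymptotically optimal among all adaptive strategies for the unrestricted problem.
Once the weight of $x$ is known, a weighing is equivalent to a Hamming-distance query.
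Therefore, the unrestricted black-box complexity of \textsc{OneMax} is $(2+o(1))n/\log_2n$.
\end{remark}

\section{Achievability for Dense Sets}
\label{sec:dense}

When $\ell$ is very small, the tentative estimates of Section \ref{sec:ensembles} have too many errors for the correctors.
We keep the corrected decoding front, but let it move through the subsets of a finite set in order of decreasing size.
The cancellation \eqref{eq:triangular} below is the one underlying \cite{Lin,Bsh}.
We use it to read off a random hash of each block.

\begin{theorem}
\label{thm:dense}
The conclusion of Theorem \ref{thm:sparse} also holds when $\ell<(\log n)^{1/3}$.
Hence it holds for every $k\le n/2$ that tends to infinity.
\end{theorem}
\begin{IEEEproof}
In this range, $\kappa=(1-o(1))\log n$.
Let $p=k/n$ and $h=-p\log p-(1-p)\log(1-p)$.
Then $h\le p(\ell+1)$ and $nh=(1+o(1))\log\binom nk$.
Fix $\gamma\in(0,1)$ with $1/(1-\gamma)<1+\epsilon$, and set
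\begin{align*}
  \nu=\Big\lfloor\log_2\frac{k}{\kappa^2}\Big\rfloor,\quad
  g=\big\lceil(1+\sigma)\kappa\,2^{\nu^{2/3}}\big\rceil,\quad
  q=\Big\lfloor\frac{2^{\nu/2-\nu^{2/3}-1}}{g}\Big\rfloor,\quad
  b=\Big\lfloor\frac{(1-\gamma)\log q}{h}\Big\rfloor .
\end{align*}
Thus $\log q=(1+o(1))\Lambda/2$ and $pb=\Omega(\kappa^{2/3})$.
Let $\mathcal A$ be the family of sets $A\subseteq\{1,\dots,\nu\}$ with $\big||A|-\nu/2\big|\le\nu^{2/3}$.
By Chebyshev's inequality, $|\mathcal A|=(1-o(1))2^\nu$.

\emph{Design.}
Permute the coins uniformly at random and cut them into blocks of size $b$.
Group the blocks into batches of $|\mathcal A|$ blocks; the last block and the last batch may be smaller.
Label the blocks of each batch by distinct members of $\mathcal A$.
Give each coin $c$ an independent uniform key $\omega_c\in\{1,\dots,q\}$.
If its block has label $A$, choose a family $\mathcal F_c$ of exactly $g\omega_c$ subsets of $A$ of even size.
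This is possible because $gq\le2^{|A|-1}$.

Each batch has one weighing for each $W\subseteq\{1,\dots,\nu\}$.
A coin $c$ of that batch, in a block with label $A$, takes part in it if $W\cap A\in\mathcal F_c$.
A \emph{level} is the union, over all batches, of the blocks whose labels have a given size.
Add a $d$-corrector for each level, with $d=k/\kappa^4\ge1+\sigma^2$.

There are at most $\nu+1$ levels, so the correctors use $O(k/\kappa^2)=o(m^*)$ weighings.
Since also $2^\nu=o(m^*)$, the total number of weighings is
\begin{align*}
  (1+o(1))\frac nb+o(m^*)=(1+o(1))\frac{m^*}{1-\gamma}.
\end{align*}

\emph{Decoder.}
For a coin $c$ in a block with label $A'$,
\begin{align}
  \label{eq:triangular}
  \sum_W(-1)^{|W\cap A|}\,\mathbf 1\{W\cap A'\in\mathcal F_c\}=
  \begin{cases}
    2^{\nu-|A|}g\,\omega_c & \text{if $A=A'$,}\\
    0 & \text{if $A\not\subseteq A'$.}
  \end{cases}
\end{align}
The second case follows by pairing sets $W$ that differ in one fixed element of $A\setminus A'$.

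The decoder treats the levels in order of decreasing label size, and subtracts each level from the outcomes once it is known.
For a block $B$ with label $A$, it sums the residual outcomes of the batch with the signs $(-1)^{|W\cap A|}$ and divides by $2^{\nu-|A|}g$.
Suppose that the earlier levels are correct.
By \eqref{eq:triangular}, the result is the \emph{hash} $\sum_{c\in B}\omega_cx_c$ plus a Gaussian of standard deviation $\sigma2^{|A|-\nu/2}/g\le1/\kappa$.
All these Gaussians are smaller than $1/2$ in absolute value, except with probability $2ne^{-\kappa^2/8}=o(1)$.
Rounding then gives the hash exactly.

The tentative estimate on $B$ is the first binary vector of weight at most $(1+\gamma)pb$ with this hash, or zero if there is none.
The corrector of the level is then applied to the tentative estimates of its blocks.

\emph{Analysis.}
Since $p\le1/2$, each vector of length $b$ and weight at most $(1+\gamma)pb$ has probability at least $e^{-(1+\gamma)bh}$ under independent Bernoulli$(p)$ entries.
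A block therefore has at most $e^{(1+\gamma)bh}\le q^{1-\gamma^2}$ candidates.
The searches cost $O(nq)$ operations in total, and the remaining work is $O(n^2)$.

Two distinct binary vectors have equal hashes with probability at most $1/q$.
Together with \eqref{eq:chernoff}, this shows that the tentative estimate computed from the true hash is wrong with probability at most
\begin{align*}
  q^{-\gamma^2}+e^{-\gamma^2pb/3}=e^{-\Omega(\kappa^{2/3})}.
\end{align*}
The expected number of errors in all these estimates is at most $ke^{\ell}e^{-\Omega(\kappa^{2/3})}=o(d)$.
Hence, with probability $1-o(1)$, each level has at most $d$ errors.
Given the partition, the estimates are independent of the correctors.
Proposition \ref{prop:corrector} and induction over the levels complete the proof.
\end{IEEEproof}

\section{Threshold Saturation Under Heavy Noise}
\label{sec:heavy}

We now let the noise variance be proportional to $k$, so that the signal-to-noise ratio stays bounded.
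The goal is \emph{almost exact recovery}, meaning $o(k)$ errors with probability $1-o(1)$.
Two changes to Section \ref{sec:saturation} are needed.
Disjoint windows are weighed together, so that no signal power is lost.
The correctors, which would now be too expensive, are replaced by a union bound over earlier errors.

\begin{theorem}
\label{thm:heavy}
Fix $\snr>0$ and $\epsilon\in(0,1)$.
Suppose that $k=o(n)$ and $\sigma^2=k/(4\,\snr)$, and let
\begin{align*}
  m^\circ\triangleq\frac{2k\ell}{\log(1+\snr)} .
\end{align*}
\begin{enumerate}[i)]
\item A random non-adaptive design with at most $(1+\epsilon)m^\circ$ weighings achieves almost exact recovery of any fixed $x$ in $O(n^2)$ operations.
\item No non-adaptive design with at most $(1-\epsilon)m^\circ$ weighings achieves almost exact recovery of a uniformly random $x$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
i) Fix $\gamma\le1/8$ with $(1+5\gamma)(1+\gamma)^2<1+\epsilon$.
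Choose a power of two $K\ge1+1/\gamma$ and an integer $w$ with $\snr/w\le(\gamma/2)\log(1+\snr)$.
Take the coupled ensemble and decoder with
\begin{align*}
  L=(K-1)w+1,\qquad \tau^2=\frac{ws}{\snr},\qquad
  r=\Big\lceil\frac{2(1+5\gamma)\ell s}{\log(1+\snr)}\Big\rceil .
\end{align*}
Then $L$ is constant and $L_w=Kw\le(1+\gamma)L$, so $rL_w\le(1+\epsilon)m^\circ$ for large $n$.
Lemma \ref{lem:gain} gives $\Gamma\ge2(1+5\gamma)(1-\gamma/2)\ell\ge2(1+4\gamma)\ell$.

For $1\le t\le w$, the windows at positions $t,t+w,\dots,t+(K-1)w$ partition the coins.
The sign vectors of the ensemble can therefore be arranged in groups $\xi^{(1)},\dots,\xi^{(K)}$ whose supports partition the coins.
Let $M$ be a $K\times K$ Hadamard matrix.
In place of each group, make the $K$ weighings with sign vectors $\sum_{i'}M_{ii'}\xi^{(i')}\in\{-1,1\}^n$, for $1\le i\le K$.
Their signed outcomes are available because $k$ is known.
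Multiplying them by $M^{\mathsf T}/K$ returns the values $\ip{\xi^{(i')}}{x}$ with independent Gaussian noises of variance
\begin{align*}
  v=\frac{4\sigma^2}{K}=\frac{k}{K\,\snr}\le\frac{\tau^2}{1+\gamma}.
\end{align*}
Since $\tau^2=\Theta(k)$, the condition $d_0+v\le\tau^2$ holds for large $n$ whenever $d_0=o(k)$.

The decoder keeps each tentative estimate without correction.
Its cost is $O(nm^\circ)=O(n^2)$.
Put
\begin{align*}
  D_0=\big\lceil\max\{k/\ell,\sqrt k\}\big\rceil,\qquad D_j=\lceil32/\gamma^2\rceil D_{j-1},\quad 1\le j\le L .
\end{align*}
As $\ell\to\infty$, we have $D_j=o(k)$ and $\log(es/D_j)=O(\log\ell)$.
Hence Lemma \ref{lem:step} applies with $D=D_j$.
The number of estimates with at most $4D_{j-1}$ errors on the first $j-1$ blocks is at most
\begin{align*}
  \Big(\frac{en}{4D_{j-1}}\Big)^{4D_{j-1}}\le e^{4D_{j-1}(\ell+\log\ell)}\le e^{5D_{j-1}\ell}.
\end{align*}
For each of them, step $j$ makes more than $2D_j$ errors with probability at most $2e^{-8D_{j-1}\ell}$.
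With probability $1-o(1)$, the partition is balanced and this happens for no such estimate and no $j$.
Since $2(D_1+\dots+D_j)\le4D_j$, induction on $j$ bounds the final number of errors by $4D_L=o(k)$.

ii) Condition on the design.
The count in any fixed set is hypergeometric, with variance at most $k/4$.
The capacity bound for the Gaussian channel gives $I(x;y^m)\le\frac m2\log(1+\snr)$.
A Hamming ball of radius $o(k)$ contains $e^{o(k\ell)}$ vectors.
By Fano's inequality, almost exact recovery therefore requires $I(x;y^m)\ge(1-o(1))\log\binom nk\ge(1-o(1))k\ell$.
Thus $m\ge(1-o(1))m^\circ$.
\end{IEEEproof}

\section{Conclusions}

Finding $k$ counterfeit coins among $n$ with high probability takes $(2+o(1))\log\binom nk/\log k$ weighings, for every $k\le n/2$ that tends to infinity.
This number is attained without adaptivity and in polynomial time, and no adaptive strategy improves on it.
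For sparse sets, spatial coupling lets a simple correlation decoder work down to the potential threshold.

Our guarantee holds for each fixed set of counterfeit coins, over the randomness of the design.
We do not determine the constant for a single non-adaptive design that must identify every set of size $k$, for which the upper bound of \cite{GK} is about $2m^*$ when $k=o(n)$.
We also make no claim about efficient decoding of uncoupled random designs.

\appendices

\section{Proofs from Section \ref{sec:prelim}}

\subsection{Proof of Proposition \ref{prop:mgf}}
\label{app:mgf}

\begin{enumerate}[i)]
\item Let $G$ be an independent standard Gaussian variable.
Averaging first over $Z$, and later over $S$, gives
\begin{align*}
  \E e^{\lambda SZ/V}\le\E e^{\lambda^2S^2/(2V)}=\E e^{\lambda SG/\sqrt V}\le\E e^{\lambda^2DG^2/(2V)}=\Big(1-\frac{\lambda^2D}{V}\Big)^{-1/2}.
\end{align*}
The claim follows from $-\log(1-t)\le t+2t^2$ for $0\le t\le1/2$.

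\item Let $\mu=\lambda-\lambda^2/2\in[0,1/2]$.
Averaging over $Z$ bounds the expectation by $\E e^{-\mu S^2/V}$.
Using $e^{-t}\le1-t+t^2/2$ for $t\ge0$, together with $\E S^2=D$ and $\E S^4\le3D^2$, we get
\begin{align*}
  \E e^{-\mu S^2/V}\le1-\frac{\mu D}{V}+\frac{3\mu^2D^2}{2V^2}\le e^{(\beta-\mu)D/V}.
\end{align*}
\end{enumerate}

\subsection{Proof of Proposition \ref{prop:corrector}}
\label{app:corrector}

A $(5d/N)$-subgaussian variable has absolute value at least $1/2$ with probability at most $2e^{-N/(40d)}\le2n^{-3}$.

\begin{enumerate}[i)]
\item The average of the $N$ weighings of $B$ is $k_B$ plus a Gaussian of variance $\sigma^2/N\le5d/N$.
Round it to the nearest integer.

\item Let $x'=x-\tilde x$ on $B$.
Subtracting $\ip{\xi_a}{\tilde x}$ from signed outcome $a$ leaves $\ip{\xi_a}{x'}+2\sigma z_a$.
For $c\in B$, compute
\begin{align*}
  \frac1N\sum_{a=1}^N\xi_{a,c}\big(\ip{\xi_a}{x'}+2\sigma z_a\big)
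  =x'_c+\frac1N\sum_{a=1}^N\xi_{a,c}\Big(\sum_{c'\ne c}\xi_{a,c'}x'_{c'}+2\sigma z_a\Big).
\end{align*}
The terms of the last sum are independent and $(d+4\sigma^2)$-subgaussian, so their average is $(5d/N)$-subgaussian.
Rounding gives $x'_c$, and a union bound over $c\in B$ finishes the proof.
\end{enumerate}

\section{Proofs from Section \ref{sec:saturation}}

\subsection{Proof of Lemma \ref{lem:step}}
\label{app:step}

Consider a weighing $a$ at position $j+i-1$.
The vector $x-\hat x$ has entries in $\{0,\pm1\}$, and at most $d_0+is$ of its nonzero entries lie in the window of $a$.
Thus $\tilde y_a$ is a sum of at most $d_0+is$ independent signs and a Gaussian of variance $v$.
It is $V_a$-subgaussian, and it remains so if some of the signs are removed.
Different weighings are independent, and $D/V_a\le\beta$.

For a set $E\subseteq B_j$ of size $D$, let $S_a=\sum_{c\in E}\xi_{a,c}$.
Then
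\begin{align*}
  T_E\triangleq\sum_{c\in E}T_c=\sum_a\frac{S_a\tilde y_a}{V_a}.
\end{align*}

First, suppose that $E$ consists of genuine coins, so that $S_a$ is independent of $\tilde y_a$.
If all coins of $E$ are declared counterfeit, then $T_E\ge(1-\gamma)D\Gamma$.
By Markov's inequality and Proposition \ref{prop:mgf}(i) with $\lambda=1-\gamma$, this has probability at most
\begin{align*}
  \exp\Big(-D\Gamma\Big[\frac{(1-\gamma)^2}{2}-\beta\Big]\Big)
  \le e^{-(1+4\gamma)(1-2\gamma)D\ell}\le e^{-(1+\gamma)D\ell},
\end{align*}
where we used $\beta\le\gamma^2/4$ and $\gamma\le1/8$.
Since $|B_j|\le se^\ell$, there are at most $(e/\beta)^De^{D\ell}\le e^{(1+\gamma^2/4)D\ell}$ such sets.
Hence $D$ or more genuine coins are misclassified with probability at most $e^{-\gamma^2D\ell/4}$.

Next, suppose that $E$ consists of counterfeit coins.
Then $\tilde y_a=S_a+Z_a$, where $Z_a$ is $V_a$-subgaussian and independent of $S_a$.
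If all coins of $E$ are declared genuine, then $T_E<(1-\gamma)D\Gamma$.
By Markov's inequality and Proposition \ref{prop:mgf}(ii) with $\lambda=\gamma$, this has probability at most
\begin{align*}
  \exp\Big(D\Gamma\Big[\gamma(1-\gamma)+\frac{\gamma^2}{2}-\gamma+\beta\Big]\Big)
  \le e^{-\gamma^2D\Gamma/4}\le e^{-\gamma^2D\ell/2}.
\end{align*}
There are at most $(e/\beta)^D\le e^{\gamma^2D\ell/4}$ such sets.
Hence $D$ or more counterfeit coins are misclassified with probability at most $e^{-\gamma^2D\ell/4}$.
Adding the two bounds proves the lemma.

\end{document}
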